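\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\cT{\mathcal T}
\def\cM{\mathcal M}
\def\cK{\mathcal K}
\def\cP{\mathcal P}
\def\be{\mathbf e}
\def\bff{\mathbf f}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{\textbf{Stability exponents for quasi-periodic time-dependent
perturbations and the Chirikov--Lochak conjecture}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a convex integrable Hamiltonian under an analytic perturbation which
is quasi-periodic in time, with $m\geq2$ frequencies. We prove exponential
stability of the actions with no arithmetic condition on the frequencies, and
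with a larger time exponent than the one previously known in the Diophantine
case. This establishes the Chirikov--Lochak conjecture for $m=2$. For every
$m\geq3$ we show that the conjecture is false. We also determine the optimal
time exponent up to an absolute constant factor.
\end{abstract}

\section{Introduction and results}

\subsection{Introduction}

Let $D\subset\R^n$ be open, bounded and convex, and let
$\T^n=\R^n/(2\pi\Z)^n$. Consider a real-analytic Hamiltonian
$h(I)+f(\theta,I)$ on $\T^n\times D$, where $h$ is convex and $f$ has size
$\varepsilon$. By Nekhoroshev's theorem \cite{Nek77}, if $\varepsilon$ is small
then every solution satisfies
\begin{equation}\label{nek}
\|I(t)-I(0)\|\leq C\varepsilon^b,\qquad |t|\leq\exp(c\,\varepsilon^{-a}),
\end{equation}
with positive constants independent of $f$. The values $a=b=1/(2n)$, predicted
by Chirikov \cite{Chi79}, were obtained by Lochak and Neishtadt
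\cite{Loc92,LN92} and by P\"oschel \cite{Pos93}. The exponent $a$ was later
improved in \cite{BM11,ZZ17}. It can be taken arbitrarily close to
$1/(2(n-2))$ when $b$ is small, and the examples of \cite{Bes96,Bes97,Zha11}
show that this is the limit. Yu and Li \cite{YL26} recently found the best $a$
for $b=1/(2n)$. These stability results extend to time-periodic perturbations,
with $n+1$ in place of $n$.

Much less is known when the perturbation depends on time through
$\varphi=t\alpha\in\T^m$, with $\alpha\in\R^m$ and $m\geq2$. With actions
$J\in\R^m$ conjugate to $\varphi$, the Hamiltonian becomes
\begin{equation}\label{Ham}\tag{H}
H(\theta,\varphi,I,J)=h(I)+\alpha\cdot J+f(\theta,\varphi,I,J),
\end{equation}
where we also allow $f$ to depend on $J$. Its integrable part is not even
quasi-convex. The usual assumption is that $\alpha$ is Diophantine with
exponent $\tau\geq m-1$: for some $\gamma>0$,
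\begin{equation}\label{dio}\tag{$\mathrm{Dio}_\tau$}
|l\cdot\alpha|\geq\gamma|l|^{-\tau},\qquad l\in\Z^m\setminus\{0\}.
\end{equation}
Here $|\cdot|$ is the $\ell^1$ norm, while $\|\cdot\|$ is the Euclidean norm.
Chirikov's heuristic argument gives $a=b=1/(2(n+m))$. Lochak \cite{LMS03}
amended it to take $\tau$ into account; we follow the formulation of
\cite{Bou16}.

\begin{conjecture}[Chirikov--Lochak]\label{conj}
If $H$ is real-analytic, $h$ is convex and $\alpha$ satisfies \eqref{dio},
then \eqref{nek} holds with $a=b=1/(2(n+1+\tau))$.
\end{conjecture}

To our knowledge, the best result so far is that of Bounemoura \cite{Bou16},
who proved \eqref{nek} with
\begin{equation}\label{bou}
a=\frac1{2(n+1)(\tau+1)},\qquad b=\frac12-na .
\end{equation}
He also treated non-Diophantine vectors, with a stability time that
deteriorates with the small divisors of $\alpha$.

We show that exponential stability holds for every $\alpha\neq0$, with an
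exponent $a$ that depends only on $n$ and $m$ and always exceeds the one in
\eqref{bou}. For $m=2$ we get Chirikov's value, which proves
Conjecture~\ref{conj} in that case. For $m\geq3$ and $n$ large, the conjecture
fails for almost every $\alpha$. Finally, the optimal value of $1/a$ is of
order
\[ m+n\min\{n,m,\sqrt\tau\}, \]
which in general is neither the sum in the conjecture nor the product in
\eqref{bou}.

\subsection{Main results}

We work in the setting of \cite{Bou16}. Let $\bar D=D\times\R^m$. For a real
set $E$, let $V_rE$ and $U_rE$ be its complex and real $r$-neighborhoods, and
let $V_s\T^{n+m}$ be the complex strip of width $s$. Fix $r_0,s_0>0$ and
$M\geq1$. We assume that $h$ is real-analytic on $V_{r_0}D$, with
\begin{equation}\label{convex}\tag{$M$}
\|\nabla^2h\|\leq M\ \text{ on }V_{r_0}D,\qquad
\nabla^2h\geq M^{-1}\mathrm{Id}\ \text{ on }U_{r_0}D .
\end{equation}
We assume that $f$ is real-analytic on $V_{s_0}\T^{n+m}\times V_{r_0}\bar D$,
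and that its Fourier coefficients satisfy
\begin{equation}\label{pert}\tag{$\varepsilon$}
|f|_{r_0,s_0}:=\sup_{V_{r_0}\bar D}\ \sum_{\nu\in\Z^{n+m}}|f_\nu(I,J)|e^{|\nu|s_0}
\leq\varepsilon .
\end{equation}
We say that \emph{stability holds with exponents $(a,b)$} if there are
$\varepsilon_0,c,C>0$ such that \eqref{nek} is true for all
$0<\varepsilon\leq\varepsilon_0$, all $f$ satisfying \eqref{pert}, and all
solutions of \eqref{Ham} with $I(0)\in D$.

\begin{theorem}\label{thm1}
Let $n\geq1$, $m\geq2$, and let $h$ satisfy \eqref{convex}. For every
$\alpha\in\R^m\setminus\{0\}$, stability holds with
\[ a=b=\frac1{2\kappa_0},\qquad
\kappa_0=n+m+\min\Big\{n(m-2),\frac{n(n+1)}2\Big\}. \]
In particular, Conjecture~\ref{conj} is true for $m=2$, and more generally
whenever $n+1+\tau\geq\kappa_0$.
\end{theorem}

Note that $\kappa_0\leq(n+1)(\tau+1)-n$ for every $\tau\geq m-1$. A Diophantine
condition gives a whole family of estimates. We write $x_+=\max\{x,0\}$.

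\begin{theorem}\label{thm2}
Assume in addition that $\alpha$ satisfies \eqref{dio}. For every integer
$1\leq p\leq m$, stability holds with $a=1/(2\kappa_p)$ and $b=1/2-\beta_pa$,
where
\[ \kappa_p=\frac{(n+p)(\tau+1)}p+n(p-2)_+,\qquad
\beta_p=n+p-1+n(p-2)_+ . \]
\end{theorem}

The case $p=1$ is \eqref{bou}. Taking $p$ close to $\sqrt\tau$, when this is
allowed, gives a longer time at the price of a larger radius.

We turn to instability. We call the pair $(n,\alpha)$ \emph{$\kappa$-unstable}
if the following holds for $h(I)=\frac12\|I\|^2$, some ball $D$ and all
$r_0,s_0$. There are $c,C>0$ and a sequence of values $\varepsilon\to0$, for
each of which some trigonometric polynomial $f(\theta,\varphi)$ satisfying
\eqref{pert} admits a solution with
\[ I([0,T])\subset D,\qquad \|I(T)-I(0)\|\geq c,\qquad
T\leq\exp\big(C\varepsilon^{-1/(2\kappa)}\big). \]
This rules out stability for all $a>1/(2\kappa)$ and $b>0$. As in the
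autonomous examples quoted above, $f$ depends on $\varepsilon$.

Following Khintchine, $\alpha$ is \emph{non-singular} if there are $c>0$ and
arbitrarily large $Q$ such that
\begin{equation}\label{good}
|l\cdot\alpha|\geq c\,Q^{1-m},\qquad l\in\Z^m,\quad 0<|l|\leq Q .
\end{equation}
Almost every $\alpha$ is non-singular \cite[Chapter V]{Cas57}. So is every badly
approximable $\alpha$, that is, every $\alpha$ satisfying \eqref{dio} with
$\tau=m-1$.

\begin{theorem}\label{thm3}
Let $n\geq2$, $m\geq3$, and let $\alpha\in\R^m$ be Diophantine and
non-singular. Then $(n,\alpha)$ is $\kappa$-unstable for
\[ \kappa=m\Big(1+\Big\lfloor\frac{n-2}{m-1}\Big\rfloor\Big). \]
Hence, for all $m\geq3$ and $\tau\geq m-1$, Conjecture~\ref{conj} is false when
$n$ is large. If $\tau<m$, it is false for $n=3m-1$.
\end{theorem}

For instance, $m=3$, $\tau=2$ and $n=8$ give $a\leq1/24$, whereas the
conjectured value is $1/22$.

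Let $\kappa_*(n,m,\tau)$ be the infimum of those $\kappa>0$ such that, for all
$\alpha$ satisfying \eqref{dio} and all $D,r_0,s_0,h$ as above, stability holds
with $a=1/(2\kappa)$ and some $b>0$.

\begin{theorem}\label{thm4}
For all $n,m\geq2$ and $\tau\geq m-1$,
\[ \frac1{600}\leq\frac{\kappa_*(n,m,\tau)}{m+n\min\{n,m,\sqrt\tau\}}\leq5 . \]
Moreover $3\lfloor n/2\rfloor\leq\kappa_*(n,3,2)\leq3n/2+3$. If $n\geq2m$ and
$\tau>m(2n+3)$, then
\[ (m-1)(n-2m+2)\leq\kappa_*(n,m,\tau)\leq(m-1)n+m . \]
\end{theorem}

The last inequalities show that, among exponents valid for all $\alpha$, the
one in Theorem~\ref{thm1} is asymptotically optimal as $n\to\infty$ with $m$
fixed.

\subsection{Strategy of the proofs and plan of the paper}

A resonance module $\Lambda\subset\Z^n\times\Z^m$ is called admissible in
\cite{Bou16} if it meets $\{0\}\times\Z^m$ trivially. Near such a resonance the
energy confines $I$, as in \cite{BG86,Pos93}. The value \eqref{bou} comes from
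choosing the Fourier cut-off so small that no other module occurs. Here we
allow the other modules and bound the drift they cause. We follow a single
orbit, add resonances one at a time, and estimate the contraction of the
frequency with the multivector of $\Lambda$. The main point is to filter this
multivector by its degree in $\R^m$. The induction then loses nothing in degree
one, and at most a fixed factor in each further degree. Weighting resonances by
covolumes is due to P\"oschel \cite{Pos93}, confinement without the energy goes
back to \cite{Nek77} (see also \cite{GCB16}), and multivectors are used in a
related way in \cite{KM98}.

For instability, we show that an orbit can follow any path which the active
resonances allow, as long as they span a non-admissible module. The proof uses
Arnold's model \cite{Arn64} and the variational method of Bessi \cite{Bes96}
(see also \cite{BBB03,Zha11}), with a slowly changing cohomology class as in
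Mather \cite{Mat93}. What remains is the arithmetic problem of finding long
paths.

Section~\ref{s2} contains the geometry of resonances, and Section~\ref{s3} the
normal form and its consequences. Theorems~\ref{thm1} and~\ref{thm2} are proved
in Section~\ref{s4}. Section~\ref{s5} turns paths into orbits.
Theorem~\ref{thm3} is proved in Section~\ref{s6} and Theorem~\ref{thm4} in
Section~\ref{s7}. Section~\ref{s8} describes what is left open.

We write $X\lesssim Y$ or $X=O(Y)$ for a bound whose constant depends only on
the fixed data, never on $\varepsilon$, $f$, the solution, or the parameters
$K,\eta,Q$. We write $X\asymp Y$ if $X\lesssim Y\lesssim X$.

\section{Geometry of resonances}\label{s2}

Fix $\alpha\in\R^m$, $K\geq1$ and $\eta>0$. A \emph{mode} is a vector
$\nu=(k,l)\in\Z^n\times\Z^m$ with $0<|\nu|\leq K$. It is \emph{active} at
$\omega\in\R^n$ if $|\nu\cdot(\omega,\alpha)|\leq K\eta$.

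\subsection{Submodules and multivectors}

We identify $\R^n$ and $\R^m$ with the factors of $\R^{n+m}$, and call them
horizontal and vertical. The exterior algebra of $\R^{n+m}$ is the orthogonal
sum of the spaces $\bigwedge\R^n\otimes\bigwedge^q\R^m$, and we call $q$ the
vertical degree. Let $\|u\|_q$ be the norm of the part of $u$ of vertical degree
at most $q$, so that $\|u\|_m=\|u\|$. Exterior multiplication does not lower the
vertical degree, hence $\|u\wedge\nu\|_q\leq K\|u\|_q$ for every mode $\nu$.

Let $\iota_y$ denote the interior product with $y$. If $u$ is decomposable,
$\|\iota_yu\|/\|u\|$ is the length of the orthogonal projection of $y$ on the
subspace represented by $u$. The identity
$\iota_y(u\wedge\nu)=\iota_yu\wedge\nu\pm(\nu\cdot y)u$ gives
\begin{equation}\label{leibniz}
\|\iota_y(u\wedge\nu)\|_q\leq K\|\iota_yu\|_q+|\nu\cdot y|\,\|u\|_q .
\end{equation}

Let $\Lambda\subset\Z^{n+m}$ be a submodule of rank $d$ whose real span
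$\langle\Lambda\rangle$ is spanned by modes. Assume that it is maximal, that is,
$\Lambda=\langle\Lambda\rangle\cap\Z^{n+m}$. Let
$\Lambda_v=\Lambda\cap(\{0\}\times\Z^m)$, let $\tilde\Lambda$ be the projection
of $\Lambda$ to $\Z^n$, and let $P_V$ be the orthogonal projection on
$V=\langle\tilde\Lambda\rangle$. We call $i=\operatorname{rank}\Lambda_v$ the
\emph{vertical rank} and $j=\dim V=d-i$ the \emph{horizontal rank}.

Let $w$, $w_v$, $\tilde w$ be the exterior products of bases of $\Lambda$,
$\Lambda_v$, $\tilde\Lambda$, an empty product being $1$. Completing a basis of
$\Lambda_v$ to one of $\Lambda$, we see that $w=\pm\tilde w\wedge w_v$ up to
terms of vertical degree larger than $i$. Therefore, for $y,\omega\in\R^n$,
\begin{equation}\label{ident}
\|w\|_i=\|\tilde w\|\|w_v\|\geq1,\qquad
\|\iota_yw\|_i=\|P_Vy\|\|w\|_i,\qquad
\|\iota_{(\omega,\alpha)}w\|_{i-1}=\|\tilde w\|\|\iota_\alpha w_v\| .
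\end{equation}
The product of $d$ independent vectors of $\Lambda$ is a non-zero integer
multiple of $w$. We may take for them either $d$ modes, or a basis of
$\Lambda_v$ and $j$ modes. This gives
\begin{equation}\label{size}
\|w\|\leq K^d,\qquad \|w\|\leq K^j\|w\|_i .
\end{equation}
If $i=0$, there is a unique $\omega_\Lambda\in V$ such that
$(\omega_\Lambda,\alpha)$ is orthogonal to $\Lambda$. Since
$\iota_{\omega_\Lambda}w=-\iota_\alpha w$, \eqref{ident} and \eqref{size} give
$\|\omega_\Lambda\|\leq K^n\|\alpha\|$.

\subsection{Resonant arcs}

Let $\omega:[0,T]\to\R^n$ be continuous, and put
$\Omega(t)=(\omega(t),\alpha)$. An \emph{arc} is a pair $(\cT,\Lambda)$, where
$\cT\subset[0,T]$ is a compact interval and $\Lambda$ is a maximal submodule,
such that:
\begin{itemize}
\item[(A1)] $\langle\Lambda\rangle$ is spanned by modes, each of which is active
somewhere on $\omega(\cT)$;
\item[(A2)] either $\cT$ is a point, or $|\nu\cdot\Omega(t)|\geq K\eta$ for all
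$t\in\cT$ and all modes $\nu\notin\Lambda$.
\end{itemize}
The interval $[0,T]$, with the maximal submodule spanned by all the modes that
are active somewhere, is an arc. We call it the \emph{full arc}. For any arc we
set
\[ \rho=\diam\omega(\cT),\qquad F_q=\max_{t\in\cT}\|\iota_{\Omega(t)}w\|_q . \]
Primes will denote the objects attached to an arc $(\cT',\Lambda')$.

\begin{lemma}\label{flag}
Let $(\cT,\Lambda)$ be an arc of rank $d\geq1$, and let $t\in\cT$. There are an
arc $(\cT',\Lambda')$ of rank $d-1$, with $t\in\cT'\subset\cT$ and
$\Lambda'\subset\Lambda$, and a mode $\nu\in\Lambda\setminus\Lambda'$ which is
active at $\omega(t')$ for some $t'\in\cT'$. Consequently, for every $q$,
\begin{equation}\label{step}
\|\iota_{\Omega(t)}w\|_q\leq KF'_q+K(\eta+\rho')\|w'\|_q .
\end{equation}
\end{lemma}

\begin{proof}
Start from $\Lambda^0=\{0\}$. Given $\Lambda^a\subset\Lambda$ of rank $a<d$, let
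$\cT^a$ be the largest subinterval of $\cT$ containing $t$ on which
$|\nu\cdot\Omega|\geq K\eta$ for all modes $\nu\in\Lambda\setminus\Lambda^a$. If
there is no such interval, put $\cT^a=\{t\}$.

Some mode of $\Lambda\setminus\Lambda^a$ is active at a time in $\cT^a$. This
follows from (A1) if $\cT^a=\cT$, and otherwise it happens at an endpoint of
$\cT^a$. Let $\Lambda^{a+1}$ be the maximal submodule spanned by this mode and
$\Lambda^a$. The intervals $\cT^a$ increase with $a$, so each
$(\cT^a,\Lambda^a)$ is an arc, and we take $a=d-1$.

Finally, $w'\wedge\nu$ is a non-zero integer multiple of $w$, and
$|\nu\cdot\Omega(t)|\leq K(\eta+\rho')$. So \eqref{leibniz} gives \eqref{step}.
\end{proof}

We call the curve $\omega$ \emph{confined} if every arc has the following two
properties.
\begin{itemize}
\item[(C1)] $\rho\lesssim\eta+\diam P_V\omega(\cT)$.
\item[(C2)] If $i=0$, then
$\rho\lesssim\eta+\max_{t\in\cT}\dist(P_V\omega(t)-\omega_\Lambda,\R e)$ for
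every unit vector $e\in V$.
\end{itemize}
In Section~\ref{s3} we check this for the frequency curve of a solution. For
the rest of this section we assume that $\omega$ is confined.

\begin{lemma}\label{diam}
For every arc, $(\eta+\rho)\|w\|_q\lesssim F_q+\eta\|w\|_q$ holds with $q=i$ and
with $q=\max\{i,1\}$.
\end{lemma}

\begin{proof}
By \eqref{ident}, $\|w\|_i\diam P_V\omega(\cT)\leq2F_i$. So (C1) gives the case
$q=i$, and also the case $d=0$.

Now let $i=0$, $d\geq1$ and $q=1$. Then $\langle\Lambda\rangle$ is the graph of
a linear map $A:V\to\R^m$. Choose an orthonormal basis $e_1,\dots,e_d$ of $V$
whose images $Ae_a$ are mutually orthogonal, with lengths
$\lambda_1\geq\dots\geq\lambda_d\geq0$. Then
\[ w=\pm\|\tilde w\|\bigwedge_a(e_a+Ae_a),\qquad
\|w\|_1^2=\|\tilde w\|^2\Big(1+\sum_a\lambda_a^2\Big). \]
Write $x=P_V\omega(t)-\omega_\Lambda=\sum x_ae_a$. Since $\Omega(t)-x$ is
orthogonal to $\Lambda$, we have $\iota_{\Omega(t)}w=\iota_xw$. Expanding
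$\iota_xw$ up to vertical degree one gives mutually orthogonal terms, and
\[ \|\iota_xw\|_1^2
=\|\tilde w\|^2\Big(\|x\|^2+\sum_{a\neq b}x_a^2\lambda_b^2\Big)
\geq\|\tilde w\|^2(1+\lambda_1^2)\sum_{a\geq2}x_a^2
\geq\frac1d\|w\|_1^2\dist(x,\R e_1)^2 . \]
We conclude by (C2) with $e=e_1$.
\end{proof}

\subsection{Estimates on resonant arcs}

\begin{proposition}\label{est1}
For every arc and every $q\geq1$,
\[ F_q\lesssim K^{d+n(q-1)}\eta,\qquad \rho\lesssim K^{d+n(i-1)_+}\eta . \]
\end{proposition}

\begin{proof}
The second bound follows from the first and Lemma~\ref{diam}, since
$\|w\|_i\geq1$. We prove the first by induction on $d$. For $d=0$ we have
$F_q=0$. For $d\geq1$, fix $t\in\cT$ and apply Lemma~\ref{flag}. By
\eqref{step}, it suffices to show that
\[ (\eta+\rho')\|w'\|_q\lesssim K^{d-1+n(q-1)}\eta . \]
Let $q'=\max\{i',1\}$. If $q<q'$, then $q<i'$ and $\|w'\|_q=0$. If $q=q'$, the
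bound follows from Lemma~\ref{diam}, \eqref{size} and the induction hypothesis.
If $q>q'$, then $\|w'\|_q\leq K^n\|w'\|_{q'}$ by \eqref{size}. The previous case
then gives the bound $K^{d-1+nq'}\eta$, and $q'\leq q-1$.
\end{proof}

The next estimate is better when $m$ is large compared with $n$.

\begin{proposition}\label{est2}
For every arc, with $\sigma=\|w\|_i/\|w\|\in[K^{-j},1]$,
\[ F_m\lesssim\sigma K^{d+j(j+1)/2}\eta,\qquad
(\eta+\rho)\|w\|\lesssim K^{d+j(j+1)/2}\eta . \]
\end{proposition}

\begin{proof}
The second bound follows from the first and Lemma~\ref{diam} with $q=i$. For the
first we again use induction on $d$, fix $t$, and apply Lemma~\ref{flag}. If
$j'=j-1$, then \eqref{step} gives
\[ \|\iota_{\Omega(t)}w\|\lesssim K^{d+j(j-1)/2}\eta
\leq\sigma K^{d+j(j+1)/2}\eta . \]

Suppose that $j'=j$, so that $V'=V$. For $y\in\R^n$ let
$B(y)=\|\iota_yw\|^2/\|w\|^2$. This is the squared length of the projection of
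$y$ on $\langle\Lambda\rangle$, and it depends only on $P_Vy$. Take an
orthonormal basis of the orthogonal complement of $\Lambda_v$ in
$\langle\Lambda\rangle$, with horizontal parts $u_1,\dots,u_j$. Then
$B(y)=\sum(u_a\cdot y)^2$, so the determinant of $B$ on $V$ is
$\|u_1\wedge\dots\wedge u_j\|^2=\sigma^2$.

The same holds for $B'$, and $B'\leq B$. Thus the eigenvalues of $B$ relative to
$B'$ are at least $1$, and their product is $(\sigma/\sigma')^2$. It follows
that $\sigma\geq\sigma'$ and $B\leq(\sigma/\sigma')^2B'$. Put
$y=\omega(t)-\omega(t')$. Since $\|w\|\leq K\|w'\|$,
\[ \|\iota_yw\|\leq K\frac\sigma{\sigma'}\|\iota_yw'\|
\leq2K\frac\sigma{\sigma'}F_m' . \]
As $\nu$ is active at time $t'$, \eqref{leibniz} gives
$\|\iota_{\Omega(t')}w\|\leq KF'_m+K^d\eta$. Hence
\[ \|\iota_{\Omega(t)}w\|\leq3K\frac\sigma{\sigma'}F_m'+K^d\eta
\lesssim\sigma K^{d+j(j+1)/2}\eta . \qedhere \]
\end{proof}

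\section{Normal form and stability estimates}\label{s3}

\subsection{Normal form}

Put $\bar h(I,J)=h(I)+\alpha\cdot J$ and
\begin{equation}\label{eta}
\eta=36\sqrt{M\varepsilon},\qquad r=\frac{8\eta}{9M}.
\end{equation}
The following is the Normal Form Lemma of \cite{Pos93}, with the constants used
in \cite{Bou16} and the lower bound $K\eta$ on the divisors. It requires neither
convexity nor admissibility.

\begin{lemma}\label{normal}
Assume \eqref{convex}, \eqref{pert}, $r\leq r_0/2$ and $Ks_0\geq6$. Let
$\Lambda$ be a maximal submodule, and let $D_*\subset U_{r_0/2}D$ be a set on
which $|\nu\cdot(\nabla h,\alpha)|\geq K\eta$ for all modes $\nu\notin\Lambda$.
Put $\bar D_*=D_*\times\R^m$. There is a real-analytic symplectic embedding
\[ \Phi:V_{s_0/6}\T^{n+m}\times V_{r/2}\bar D_*\to
V_{s_0}\T^{n+m}\times V_r\bar D_* \]
which moves the actions by at most $r/64$, whose real image contains
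$\T^{n+m}\times\bar D_*$, and such that $H\circ\Phi=\bar h+g+f_*$. Here $g$ has
harmonics only in $\Lambda$, and
\[ |g+f_*|_{r/2,s_0/6}\leq2\varepsilon,\qquad
|f_*|_{r/2,s_0/6}\leq e^{-Ks_0/6}\varepsilon . \]
\end{lemma}

\subsection{Confinement of the frequency curve}

\begin{proposition}\label{confined}
Assume \eqref{convex}, \eqref{pert}, \eqref{eta}, $r\leq r_0/2$ and $Ks_0\geq6$.
Consider a solution with $I([0,T])\subset U_{r_0/2}D$ and $T\leq e^{Ks_0/7}$.
Then $\omega(t)=\nabla h(I(t))$ is confined.
\end{proposition}

\begin{proof}
Let $(\cT,\Lambda)$ be an arc. We may assume that $\cT$ is not a point. By (A2),
Lemma~\ref{normal} applies to $D_*=I(\cT)$. Let $(\tilde I,\tilde J)$ be the
actions of the solution in the new coordinates, and let
$\tilde\omega=\nabla h(\tilde I)=\omega+O(\eta)$. For $t,t'\in\cT$ put
$\Delta=\tilde I(t')-\tilde I(t)$ and $\Delta_J=\tilde J(t')-\tilde J(t)$.

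Only $f_*$ moves the actions transversally to $\Lambda$. So the component of
$(\Delta,\Delta_J)$ orthogonal to $\Lambda$ is
$O(\varepsilon Te^{-Ks_0/6})=O(\varepsilon K^{-n})$. In particular
$\dist(\Delta,V)\lesssim\varepsilon$. Since $\nabla h$ is bounded,
\[ M^{-1}\|\Delta\|^2\leq(\tilde\omega(t')-\tilde\omega(t))\cdot\Delta
\leq\|P_V(\tilde\omega(t')-\tilde\omega(t))\|\,\|\Delta\|+O(\varepsilon). \]
This proves (C1).

Now let $i=0$. The vector $(\omega_\Lambda,\alpha)$ is orthogonal to $\Lambda$
and has norm $O(K^n)$, so
$\omega_\Lambda\cdot\Delta+\alpha\cdot\Delta_J=O(\varepsilon)$. Conservation of
energy then gives
\[ h(\tilde I(t'))-h(\tilde I(t))=\omega_\Lambda\cdot\Delta+O(\varepsilon). \]
Put $x=P_V\tilde\omega-\omega_\Lambda$. Taylor's formula at each of the two
endpoints yields
\begin{equation}\label{signs}
\frac{\|\Delta\|^2}{2M}\leq-x(t)\cdot\Delta+O(\varepsilon),\qquad
\frac{\|\Delta\|^2}{2M}\leq x(t')\cdot\Delta+O(\varepsilon).
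\end{equation}
Let $R$ be the right-hand side of (C2), so that $x=(x\cdot e)e+O(R)$ on $\cT$.
If $\|\Delta\|>CR$ with $C$ large enough, \eqref{signs} forces $x(t)\cdot e$ and
$x(t')\cdot e$ to have strictly opposite signs. Hence $\tilde I(\cT)$ cannot
contain three points at mutual distances larger than $CR$. As it is connected,
its diameter is at most $2CR$. This proves (C2).
\end{proof}

\section{Proof of the stability results}\label{s4}

\begin{proof}[Proof of Theorems~\ref{thm1} and~\ref{thm2}]
For Theorem~\ref{thm1} put $p=m$, $\kappa=\kappa_0$ and $\beta=\kappa_0-1$. For
Theorem~\ref{thm2} put $\kappa=\kappa_p$ and $\beta=\beta_p$. In both cases
$\beta<\kappa$. Define $\eta$ by \eqref{eta}, and define $K$ by
$K^\kappa\eta=c_1$, where $c_1$ is a small constant. Take a solution with
$I(0)\in D$, and any $T\leq e^{Ks_0/7}$ such that $\|I(t)-I(0)\|\leq r_0/4$ on
$[0,T]$. For small $\varepsilon$, Proposition~\ref{confined} applies.

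We claim that the full arc has vertical rank at most $p-1$. Suppose not. In
Lemma~\ref{flag} the vertical rank drops by at most one, so there is an arc with
$i=p$, and then $d\leq n+p$. For this arc, \eqref{ident} gives
$\|\iota_\alpha w_v\|\leq F_{p-1}$.

In the case of Theorem~\ref{thm1} we have $\Lambda_v=\Z^m$, so
$\|\iota_\alpha w_v\|=\|\alpha\|$. Propositions~\ref{est1} and~\ref{est2} give
$\|\alpha\|\lesssim K^{\kappa_0}\eta=c_1$.

In the case of Theorem~\ref{thm2}, Minkowski's theorem gives a non-zero
$l\in\Lambda_v$ with $|l|\lesssim\|w_v\|^{1/p}$. Since $\|w_v\|\leq K^{n+p}$ and
$\tau+1\geq p$,
\[ \|\iota_\alpha w_v\|\geq\|w_v\|\frac{|l\cdot\alpha|}{|l|}
\gtrsim\|w_v\|^{1-(\tau+1)/p}\geq K^{n+p-(n+p)(\tau+1)/p}. \]
On the other hand, Proposition~\ref{est1} and $F_0\leq F_1$ give
$F_{p-1}\lesssim K^{n+p+n(p-2)_+}\eta$. Hence $1\lesssim K^{\kappa_p}\eta=c_1$.

In both cases we reach a contradiction if $c_1$ is small, and the claim follows.

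The full arc therefore has $i\leq p-1$ and $d\leq n+p-1$. By
Propositions~\ref{est1} and~\ref{est2},
\[ \diam I([0,T])\leq M\rho\lesssim K^\beta\eta
\lesssim\varepsilon^{\frac12-\frac\beta{2\kappa}}=\varepsilon^b . \]
This is less than $r_0/4$ for small $\varepsilon$. The vector field is bounded
on the region considered, so by continuation we may take $T=e^{Ks_0/7}$.
Negative times are treated in the same way. Since $K\asymp\varepsilon^{-a}$,
this is \eqref{nek}.
\end{proof}

\section{Diffusion along resonant paths}\label{s5}

From now on $h(I)=\frac12\|I\|^2$ and $\alpha$ is Diophantine. We write
$\theta=(x,q)\in\T^{n-1}\times\T$ and use $q$ as the angle of a pendulum. Modes
are now taken in $\Z^{n-1}\times\Z^m$.

A \emph{$(K,\eta)$-path} is a polygonal path in $\R^{n-1}$, each edge of which
carries a set $E$ of modes such that:
\begin{itemize}
\item[(P1)] the modes of $E$ are active along the whole edge;
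\item[(P2)] the edge is parallel to the span $V$ of their horizontal parts;
\item[(P3)] the span of $E$ contains a non-zero vertical vector.
\end{itemize}

\begin{proposition}\label{diffusion}
Let $\kappa>0$. Suppose that for arbitrarily large $K$ there is a
$(K,\eta)$-path with $\eta\asymp K^{-\kappa}$ and $K^{O(1)}$ edges, which lies in
a fixed ball and whose endpoints are at distance $\gtrsim1$. Then $(n,\alpha)$ is
$\kappa$-unstable.
\end{proposition}

\subsection{The perturbation and one turn of the pendulum}

Let $\lambda=(2K+1)^{-n-m}$, $\mu=e^{-K\max\{9,s_0\}}$ and $U(q)=1-\cos q$.
Define
\[ G(x,\varphi)=\lambda\sum_{0<|\nu|\leq K}\big(1-\cos\nu\cdot(x,\varphi)\big),
\qquad f=-\eta^2U(q)\big(1+\mu G(x,\varphi)\big). \]
Then $0\leq G\leq1$, $\|\nabla G\|\leq1$ and $|f|_{r_0,s_0}\lesssim\eta^2$. We
take $\eta t$ as the new time and still call it $t$. Then
$I=\eta(\dot x,\dot q)$, and the Lagrangian is
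\[ L=\tfrac12\|\dot x\|^2+\tfrac12\dot q^2+U(q)\big(1+\mu g(x,t)\big),\qquad
g(x,t)=G(x,t\alpha/\eta). \]

For $c\in\R^{n-1}$ put $L_c=L-c\cdot\dot x+\frac12\|c\|^2$. Given $X=(x,t)$ and
$X'=(x',t')$ with $t<t'$, let $A_c(X,X')$ be the minimum of $\int_t^{t'}L_c$
over the curves in $\T^{n-1}\times\R$ going from $(x,-\pi)$ to $(x',\pi)$. By
Tonelli's theory the minimum is attained on a solution, and it is continuous in
$X,X'$. Define
\[ \cM_c^\pm(x,t)=\int_{\pm s\geq0}\frac{2\,g(x+cs,t+s)}{\cosh^2s}\,ds . \]

\begin{lemma}\label{turn}
If $K$ is large and $t'-t\geq\mu^{-2}$, then
\[ A_c(X,X')=8+\mu\cM_c^+(X)+\mu\cM_c^-(X')+O(\mu^{5/4}). \]
Along a minimizer $\dot x-c$ and $\dot q$ are $O(1)$, and $\dot q>0$ at both
endpoints.
\end{lemma}

\begin{proof}
Put $W(q)=2|\sin(q/2)|$. Then $U=W^2/2$ and $\int_{-\pi}^\pi W=8$, so
\begin{equation}\label{squares}
\int L_c=8+\frac12\int\|\dot x-c\|^2+\frac12\int(\dot q-W(q))^2+\mu\int U(q)g .
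\end{equation}
The separatrix $q_0(s)=-4\arctan e^{-s}$ satisfies $q_0(0)=-\pi$,
$\dot q_0=W(q_0)$ and $U(q_0)=2/\cosh^2s$.

For the upper bound, let $x$ have constant velocity $c+O((t'-t)^{-1})$. Let $q$
follow $q_0(\cdot-t)$ and then $-q_0(t'-\cdot)$, with a linear junction of unit
duration in the middle. By \eqref{squares}, the action of this curve is
$8+\mu\cM_c^+(X)+\mu\cM^-_c(X')+O(\mu^2)$.

Since $g\geq0$, the two integrals of squares in \eqref{squares} are therefore
$O(\mu)$ on a minimizer. Define $S$ by $e^S=\mu^{-1/8}$. The function $W$ is
$1$-Lipschitz, so the Cauchy--Schwarz and Gronwall inequalities give, for
$0\leq s\leq S$,
\[ \|x(t+s)-x(t)-cs\|+|q(t+s)-q_0(s)|\lesssim\sqrt{\mu S}\,e^S
=\sqrt S\,\mu^{3/8}. \]
As $e^{-2S}=\mu^{1/4}$, we get $\int_t^{t+S}U(q)g=\cM_c^+(X)+O(\mu^{1/4})$. The
same argument applies near $t'$, and the rest of $\int U(q)g$ is non-negative.
This is the lower bound.

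Finally, the equations of motion bound $\ddot x$ and $\ddot q$. Together with
the bounds on the integrals of squares, this shows that $\dot x-c$ and $\dot q$
are $O(1)$. Together with the closeness to $q_0$, it gives $\dot q=2+o(1)$ at the
endpoints.
\end{proof}

For $\nu=(k,l)$ put $\hat\nu=(k,l\cdot\alpha/\eta)\in\R^n$. The Fourier
transform of $2/\cosh^2s$ is
\[ \chi(z)=\frac{2\pi z}{\sinh(\pi z/2)}\geq4e^{-\pi|z|/2}. \]
Hence, up to a constant depending on $c$, the sum $\cM^+_c+\cM^-_c$ equals
\begin{equation}\label{melnikov}
\cM_c(X)=\lambda\sum_{0<|\nu|\leq K}\chi\big(\hat\nu\cdot(c,1)\big)
\big(1-\cos\hat\nu\cdot X\big).
\end{equation}
All the terms are non-negative. If $\nu$ is active at $\eta c$, then
$|\hat\nu\cdot(c,1)|\leq K$, and the coefficient of $1-\cos\hat\nu\cdot X$ is at
least $\lambda e^{-2K}$.

\subsection{Construction of the orbit}

\begin{proof}[Proof of Proposition~\ref{diffusion}]
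Subdivide the path by points $\omega_0,\dots,\omega_N$, with $N\leq\mu^{-3}$, so
that $\omega_{i-1}$ and $\omega_i$ lie on a common edge at distance at most
$\mu^2$. Let $E_i$ and $V_i$ be the data of this edge, and put
$c_i=\omega_i/\eta$. By Dirichlet's theorem there is $\bar T$ with
\[ 2\mu^{-2}\leq\bar T\lesssim\mu^{-2-4m},\qquad
\dist(\bar T\alpha/\eta,2\pi\Z^m)\leq\mu^4 . \]
Put $\bar X_i=(0,i\bar T)$. By \eqref{melnikov}, $\cM_{c_i}(\bar X_i)=O(\mu)$.
For $1\leq i\leq N$ let
\[ B_i=\{Y\in\R^n:\ |\hat\nu\cdot Y|\leq\pi\text{ for all }\nu\in E_i\},\qquad
\zeta_i=\big(c_{i-1}-c_i,\ \tfrac12\|c_i\|^2-\tfrac12\|c_{i-1}\|^2\big). \]

Let $Y=(y,u)\in B_i$. By (P3) and Cramer's rule, some integer combination of
modes of $E_i$, with coefficients $K^{O(1)}$, is a non-zero vertical vector
$(0,l)$. Thus $|l\cdot\alpha||u|\leq K^{O(1)}\eta$. Since $\alpha$ is
Diophantine, $|u|\leq K^{O(1)}\eta$. It follows that $|k\cdot y|\leq K^{O(1)}$
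for the horizontal part $k$ of each mode of $E_i$, and so
$\|P_{V_i}y\|\leq K^{O(1)}$. By (P2),
\begin{equation}\label{jump}
|\zeta_i\cdot Y|\leq K^{O(1)}\mu^2,\qquad Y\in B_i .
\end{equation}
We also see that $B_i$ is compact modulo the translations of $y$ by
$2\pi\Z^{n-1}\cap V_i^\perp$.

Put $X_i=\bar X_i+Y_i$, with $Y_0=Y_{N+1}=0$. On $B_1\times\dots\times B_N$
consider the function
\[ \mathcal A=\sum_{i=0}^NA_{c_i}(X_i,X_{i+1})+\sum_{i=1}^N\zeta_i\cdot Y_i . \]
It is invariant under those translations, so it attains its minimum. Suppose
that, at the minimum, $|\hat\nu\cdot Y_i|=\pi$ for some $i$ and some
$\nu\in E_i$. We have $\cM^-_{c_{i-1}}=\cM_{c_i}^-+O(\mu^2/\eta)$. So by
Lemma~\ref{turn}, \eqref{jump} and (P1), replacing $Y_i$ by $0$ decreases
$\mathcal A$ by
\[ \mu\big(\cM_{c_i}(X_i)-\cM_{c_i}(\bar X_i)\big)+O(\mu^{5/4})
\geq\mu\big(\lambda e^{-2K}-O(\mu^{1/4})\big)>0 . \]
This is impossible, so each $Y_i$ lies in the interior of $B_i$.

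Write $X_i=(x_i,t_i)$. Concatenate the minimizers and lift them to a continuous
curve in $\R^n$ with $q(t_i)=(2i-1)\pi$. Consider the nearby broken curves with
the same endpoints and the same values of $q$ at the corners, the $X_i$ being
free. Summation by parts shows that, on these curves, $\int L$ differs by a
constant from $\sum\int L_{c_i}+\sum\zeta_i\cdot Y_i$. So our curve minimizes
$\int L$ among them.

Varying $x_i$ shows that $\dot x$ is continuous at $t_i$. Varying $t_i$ shows
that the energy is continuous there, and hence so is $\dot q^2$. Both one-sided
values of $\dot q$ are positive, so the curve is a solution.

By Lemma~\ref{turn}, $I=(\omega_i,0)+O(\eta)$ on $[t_i,t_{i+1}]$. The total
duration, in the original time, is $(N+1)\bar T/\eta\leq e^{O(K)}$. We conclude
by taking $\varepsilon\asymp\eta^2\asymp K^{-2\kappa}$.
\end{proof}

\section{Failure of the conjecture for three or more frequencies}\label{s6}

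Multiplying $\alpha$ and a path by a fixed non-zero number only changes $\eta$
by a constant factor. So we assume from now on that $\alpha_1=1$. We call $Q$
\emph{good} if \eqref{good} holds. Every number in $[Q/2,Q]$ is then good with
the constant $2^{1-m}c$. Hence, for any given $p\geq1$, a non-singular $\alpha$
has arbitrarily large good values of the form $K^p$, with $K$ an integer.

\begin{lemma}\label{arith}
Let $Q$ be good.
\begin{itemize}
\item[(i)] For every $y\in[0,1]$ there is $l\in\Z^m$ with $|l|\lesssim Q$ and
$|l\cdot\alpha-y|\lesssim Q^{1-m}$.
\item[(ii)] There are $l^1,\dots,l^{m-1}\in\Z^m$ with $0<|l^i|\lesssim Q$, and
an affine map $z\mapsto\alpha(z)$ from $\R^{m-1}$ to $\{1\}\times\R^{m-1}$, such
that
\[ l^i\cdot\alpha(z)=Q^{1-m}z_i,\qquad
\|\alpha(z)-\alpha\|\lesssim(1+\|z\|)Q^{-m}. \]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Psi(l)=(Q^{m-1}l\cdot\alpha,\,l_2/Q,\dots,l_m/Q)$. The lattice
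$\Psi(\Z^m)$ has covolume one, and its non-zero vectors have length $\gtrsim1$.
By Minkowski's second theorem, it contains independent vectors
$\Psi(l^1),\dots,\Psi(l^m)$ of length $O(1)$. So it has a point within $O(1)$ of
$(Q^{m-1}y,0,\dots,0)$, which gives (i).

The determinant of these vectors is at least $1$ in absolute value. After
reordering, the last $m-1$ coordinates of $\Psi(l^1),\dots,\Psi(l^{m-1})$
therefore form a matrix with bounded inverse. For (ii), solve the equations
$\Psi(l^i)\cdot(1,v)=z_i$ for $v$, and put $\alpha(z)=\alpha+Q^{-m}(0,v)$.
\end{proof}

Here is a first application. Take $Q=K$ and cut $[0,1]$ into edges of length
$K^{1-m}$. Give each edge the modes $(0,l^1)$ and $(1,-l)$, with $l$ as in (i).
This is a $(CK,CK^{-m})$-path. Here and below, unused coordinates of $\R^{n-1}$
are set to zero. So, for $\alpha$ Diophantine and non-singular,
\begin{equation}\label{basic}
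(n,\alpha)\text{ is $m$-unstable for all }n,m\geq2 .
\end{equation}

To do better, we use the spare actions to imitate a forcing vector $\alpha'$
close to $\alpha$, whose harmonics of order $K^{p+1}$ are represented by modes
of order $K$. One of the $m-1$ parameters of $\alpha'$ is spent on (P3). When
$m\geq3$, another one is left to move with.

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $p=\lfloor(n-2)/(m-1)\rfloor$, and let $Q=K^{p+1}$ be good. We use the
coordinates $(y,\omega)\in\R\times\R^{(m-1)p}$. Let $\bff_{i,a}$, for
$2\leq i\leq m$ and $1\leq a\leq p$, be the standard basis of $\Z^{(m-1)p}$, and
let $\be_1,\dots,\be_m$ be that of $\Z^m$. Put
\[ b_{i,a}=K^a\be_i-\lfloor K^a\alpha_i\rfloor\be_1\quad(0\leq a\leq p),\qquad
\bff_{i,0}=b_{i,0}. \]
Note that $b_{i,a}\cdot\alpha\in[0,1)$. Let
$\Gamma:\Z^{(m-1)p}\times\Z^m\to\Z^m$ be the homomorphism which is the identity
on $\Z^m$ and sends $\bff_{i,a}$ to $b_{i,a}$. It has the following three
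properties.

First, its kernel is generated by the vectors
\begin{equation}\label{kernel}
\bff_{i,a}-K\bff_{i,a-1}
+\big(\lfloor K^a\alpha_i\rfloor-K\lfloor K^{a-1}\alpha_i\rfloor\big)\be_1,
\qquad1\leq a\leq p .
\end{equation}
Indeed they lie in the kernel, and their horizontal parts form a basis of
$\Z^{(m-1)p}$. They have size $O(K)$.

Second, every $l\in\Z^m$ with $|l|\lesssim Q$ and $|l\cdot\alpha|\lesssim1$ has a
preimage $\nu(l)$ of size $O(K)$. To find it, write
$l_i=\sum_{a=0}^pk_{i,a}K^a$ with $k_{i,a}=O(K)$ for $i\geq2$. Take
$\nu(l)=\sum k_{i,a}\bff_{i,a}+l_1'\be_1$, where the integer $l_1'$ is determined
by $\Gamma(\nu(l))=l$. The scalar product of this equation with $\alpha$ gives
$l_1'=O(K)$.

Third, let $\alpha'=\alpha+O(Q^{-m})$, and define the bounded vector
$\omega(\alpha')$ by $\omega_{i,a}(\alpha')=b_{i,a}\cdot\alpha'$. Then for
$|\nu|\lesssim K$,
\begin{equation}\label{imitate}
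\nu\cdot(\omega(\alpha'),\alpha)=\Gamma(\nu)\cdot\alpha'+O(KQ^{-m}).
\end{equation}

Since $m\geq3$, we can put $\alpha_\sigma=\alpha(0,\sigma,0,\dots,0)$, where
$\sigma$ will stay bounded. Then $l^1\cdot\alpha_\sigma=0$ and
$l^2\cdot\alpha_\sigma=Q^{1-m}\sigma$. Let $E_0$ consist of $\nu(l^1)$ and the
vectors \eqref{kernel}. By \eqref{imitate} they are all active at
$(y,\omega(\alpha_\sigma))$, for the parameters $(CK,CQ^{-m})$. Their span
contains the vertical vector $l^1$. So any change of $\sigma$ with $y$ fixed is
an edge satisfying (P1)--(P3).

Let $y_0\in[0,1]$, and take $l$ as in Lemma~\ref{arith}(i). Then
\[ l\cdot\alpha_\sigma=y_0+Q^{1-m}(A+B\sigma),\qquad A,B=O(1). \]
By adding a bounded multiple of $l^2$ to $l$, we arrange that $1\leq B\leq2$.
Consider the segment
\[ \sigma\mapsto\big(l\cdot\alpha_\sigma,\ \omega(\alpha_\sigma)\big),\qquad
-A/B\leq\sigma\leq(1-A)/B . \]
Along it, $y$ increases from $y_0$ to $y_0+Q^{1-m}$. By \eqref{imitate}, the mode
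$(1,-\nu(l))$ is active on it. The horizontal parts of this mode and of $E_0$
span $\R\times\R^{(m-1)p}$, so the segment also satisfies (P1)--(P3).

Alternating the two kinds of edges, we go from $y=0$ to $y=1$ along a bounded
$(CK,CQ^{-m})$-path with at most $2Q^{m-1}$ edges.
Proposition~\ref{diffusion} applies with $\kappa=m(p+1)$.

Finally, $\kappa/n\to m/(m-1)>1$ as $n\to\infty$, so $\kappa>n+1+\tau$ for large
$n$. For $n=3m-1$ we have $\kappa=4m$ and $n+1+\tau=3m+\tau$.
\end{proof}

\section{The size of the optimal exponent}\label{s7}

\subsection{Paths with several scales}

Let $r,p\geq1$ and $s\geq2$ be integers. We consider the following condition:
for infinitely many integers $K$ there are $\ell_1,\dots,\ell_r\in\Z^m$ with
\begin{equation}\label{scales}
|\ell_i|\lesssim K^p,\qquad \ell_i\cdot\alpha\asymp K^{-is}.
\end{equation}

\begin{proposition}\label{multi}
If $\alpha$ is Diophantine and satisfies \eqref{scales}, and if
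$n\geq s+r(p+1)$, then $(n,\alpha)$ is $rs$-unstable.
\end{proposition}

\begin{proof}
Put $L=K^s$, $j=s+r-1$, and $\delta_i=\ell_{r-i}\cdot\alpha\asymp L^{i-r}$ for
$0\leq i<r$. We construct a $(CK,C\delta_0)$-path in $\R^j\times\R^{rp}$. There is
room for it, since $j+rp\leq n-1$.

\emph{Step 1: frozen coordinates.} For each $\ell=\ell_i$, let $\ell^{(a)}$ be an
integer vector nearest to $K^{a-p}\ell$ for $1\leq a\leq p$, and let
$\ell^{(0)}=0$. We freeze $p$ coordinates at the bounded values
$\omega_a=\ell^{(a)}\cdot\alpha$. With $\omega_0=0$, they satisfy the exact
resonances of order $O(K)$
\[ \omega_a-K\omega_{a-1}-(\ell^{(a)}-K\ell^{(a-1)})\cdot\alpha=0 . \]
Each $\delta_i$ is now the value of a frozen coordinate.

To every edge we attach the $rp$ modes of these resonances, whose horizontal
parts span $\R^{rp}$. We also attach the unit vector of the coordinate whose
value is $\delta_0$, which is an active mode. The span of all these modes
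contains $(0,\ell_r)$, so (P3) holds.

Say that $k\in\Z^j$ is \emph{$i$-active} on a segment of $\R^j$ if, for some
integers $b_1,\dots,b_i=O(K)$,
\[ |k\cdot x-b_1\delta_1-\dots-b_i\delta_i|\lesssim K\delta_0 \]
along the segment. If $|k|\lesssim K$, then $k$ and the $b$'s define an active
mode. It remains to find a suitable path in $\R^j$ whose edges are parallel to
spans of such vectors $k$.

\emph{Step 2: a thin set of integer vectors.} For $A\subset\{1,\dots,j\}$, we
view $\R^A$ as a coordinate subspace of $\R^j$. Let $|A|=s$. The set of
$\xi\in[1,2]^j$ such that $|k\cdot\xi|\leq cK/L$ for some $k\in\Z^A$ with
$0<|k|\leq K$ has measure
\[ \lesssim cK^{1-s}\sum_k|k|^{-1}\lesssim c . \]
Fix a small $c$, and choose $\xi$ outside all these sets.

The convex body $\{k\in\R^A:|k|\leq K,\ |k\cdot\xi|\leq cK/L\}$ has volume
$\gtrsim1$ and contains no non-zero integer point. By Minkowski's second
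theorem, a bounded dilate of it contains $s$ independent integer vectors. Given
$a\in A$, take a real vector of $\R^A\cap\xi^\perp$ of size $O(K)$ whose $a$-th
coordinate is a large multiple of $K$, and round its coordinates in this basis.
This gives an integer vector with $k_a\geq K$.

We conclude that, for a suitable constant $C_1$ and all $A$ with $|A|\geq s$, the
set
\[ \cK_A=\{k\in\Z^A:\ |k|\leq C_1K,\ |k\cdot\xi|\leq C_1K/L\} \]
spans $\R^A$ and contains, for each $a\in A$, a vector with $k_a\geq K$.

\emph{Step 3: induction on the scale.} Let $R$ be a large constant, and let
$\xi_A$ be the projection of $\xi$ on $\R^A$. Let $\cP_A$ be a lattice path in
$\Z^A$, starting at $0$, whose steps are standard basis vectors $\be_a$. We
choose it to follow the segment $[0,RL]\xi_A$ from end to end, within a distance
depending only on $j$. Define
\[ X_0(A)=[0,RL\delta_0]\,\xi_A,\qquad X_i(A)=X_{i-1}(A)+\delta_i\cP_A . \]
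The set $X_i(A)$ is a union of $K^{O(1)}$ translates of $X_0(A)$. We have
\begin{equation}\label{translate}
k\cdot v\in\Z,\qquad k\cdot v=O(K)\qquad(k\in\cK_A,\ v\in\cP_A).
\end{equation}
So every $k\in\cK_A$ is $i$-active on each of these translates.

By an \emph{$(i,A)$-path} we mean a polygonal path in $\R^A$ with $K^{O(1)}$
edges, within distance $O(L\delta_i)$ of the origin, each edge of which is
parallel to the span of the vectors of $\cK_A$ that are $i$-active on it. We
claim that \emph{if $|A|\geq s+i$, then every point of $X_i(A)$ is joined to $0$
by an $(i,A)$-path.}

This is clear for $i=0$. Let $i\geq1$, $a\in A$ and $A'=A\setminus\{a\}$. We
first join $0$ to $\delta_i\be_a$. Choose $k\in\cK_A$ with $k_a\geq K$, and put
$Y(x)=-k\cdot x/k_a$ for $x\in\R^{A'}$. This linear form has norm at most $C_1$,
and $Y(\xi_{A'})=\xi_a+O(1/L)\geq1/2$. If $R$ is large enough, then
\[ Y(X_u(A'))\supset[0,RL\delta_u/3],\qquad 0\leq u\leq i-1 . \]
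This is obvious for $u=0$, and follows for $u\geq1$ by induction. Indeed, the
values of $Y$ along $\delta_u\cP_{A'}$ start at $0$, end beyond $RL\delta_u/3$,
and move by steps of at most $C_1\delta_u\leq RL\delta_{u-1}/3$.

In particular $Y(X_{i-1}(A'))\supset[0,\delta_i]$. So $[0,\delta_i]$ splits into
$K^{O(1)}$ intervals $[y,y']=Y([x,x'])$, where each $[x,x']$ lies in one of the
segments of $X_{i-1}(A')$. For each of them, follow the route
\[ y\be_a\ \longrightarrow\ x+y\be_a\ \longrightarrow\ x'+y'\be_a\
\longrightarrow\ y'\be_a . \]
For the first and last parts we use the induction hypothesis for $(i-1,A')$.
This is allowed because a translation along $\be_a$ does not affect the vectors
of $\cK_{A'}$. The middle part is a single edge. It lies in $k^\perp$, and all of
$\cK_{A'}$ is $(i-1)$-active on it. Together with $k$, these vectors span $\R^A$.
We have thus joined $0$ to $\delta_i\be_a$, for every $a\in A$.

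By \eqref{translate}, a translation by a point of $\delta_i\cP_A$ preserves
$i$-activity. So we can concatenate translates of these paths and reach any point
of $\delta_i\cP_A$. A translate of an $(i-1,A)$-path then leads to any point of
$X_i(A)$. This proves the claim.

Take $i=r-1$ and $A=\{1,\dots,j\}$. The set $X_i(A)$ contains a point of norm
$\asymp L\delta_{r-1}\asymp1$. Since $\delta_0\asymp K^{-rs}$,
Proposition~\ref{diffusion} applies with $\kappa=rs$.
\end{proof}

\subsection{Frequencies with prescribed scales}

\begin{lemma}\label{exist}
{\rm(a)} If $rs\leq p(m-1)$, every non-singular $\alpha$ satisfies
\eqref{scales}.

{\rm(b)} If $r\leq m-1$ and $\tau>3m+2rs/p$, some $\alpha$ satisfies both
\eqref{dio} and \eqref{scales}.
\end{lemma}

\begin{proof}
For (a), apply Lemma~\ref{arith}(i) with $Q=K^p$ and $y=CK^{-is}$, where $C$ is
a large constant.

For (b), we work in the hyperplane $\alpha_1=1$. Almost every $\alpha$ is
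non-singular and Diophantine with exponent $m$. Let $\mathcal G$ be the set of
such $\alpha$ for which, in addition, $|l\cdot\alpha|>\gamma|l|^{-\tau}$ for all
$l\neq0$. We fix $\gamma<1$ so small that $\mathcal G$ is not empty. Let $O_K$ be
the open set of $\alpha$ for which there are $\ell_1,\dots,\ell_r$ with
\[ |\ell_i|\leq K^p,\qquad K^{-is}<\ell_i\cdot\alpha<2K^{-is}. \]
We show that each $\alpha\in\mathcal G$ is a limit of points of
$\mathcal G\cap O_K$ with $K\to\infty$. Baire's theorem in the closure of
$\mathcal G$ then gives (b).

Let $Q$ be large and good for $\alpha$. Choose an integer $K$ with
$K^p\asymp Q$, such that $K^p$ bounds the integer vectors of Lemma~\ref{arith}.
For $i\leq r$ with $is\geq p(m-1)$, put $\ell_i=l^i$ and
$z_i=\frac32Q^{m-1}K^{-is}=O(1)$. Set the other coordinates of $z$ to zero. For
the remaining $i\leq r$, take $\ell_i$ from Lemma~\ref{arith}(i) with
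$y=\frac32K^{-is}$. In all cases
$\ell_i\cdot\alpha(z)=(\frac32+o(1))K^{-is}$. So the ball $B$ with center
$\alpha(z)$ and radius $Q^{-m-rs/p}$ lies in $O_K$. It also lies within
$O(Q^{-m})$ of $\alpha$.

Let $\alpha'\in B$. For $0<|l|\leq\sqrt Q$ we have
$|l\cdot\alpha|\gtrsim Q^{-m/2}$ and
$|l\cdot(\alpha'-\alpha)|\lesssim Q^{1/2-m}$. Thus
$l\cdot\alpha'=(1+o(1))\,l\cdot\alpha$, uniformly in these $l$. Moreover
$\inf_l|l\cdot\alpha||l|^\tau>\gamma$, because $\tau>m$. So
$|l\cdot\alpha'|>\gamma|l|^{-\tau}$ for $0<|l|\leq\sqrt Q$. The proportion of $B$
on which this inequality fails for some $|l|>\sqrt Q$ is
\[ \lesssim Q^{m+rs/p}\sum_{|l|>\sqrt Q}|l|^{-\tau}
\lesssim Q^{m+rs/p+(m-\tau)/2}=o(1). \]
Hence $B$ meets $\mathcal G$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm4}}

Put $\varrho=\min\{n,m,\sqrt\tau\}\geq1$.

\emph{Upper bound.} If $\varrho=\min\{n,m\}$, Theorem~\ref{thm1} gives
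$\kappa_*\leq m+2n\varrho$. Otherwise $p=\lceil\sqrt\tau\rceil\leq\min\{n,m\}$,
and Theorem~\ref{thm2} gives
$\kappa_*\leq4n\sqrt\tau+n\sqrt\tau=5n\varrho$.

\emph{Lower bound.} A badly approximable vector satisfies \eqref{dio}, so
\eqref{basic} gives $\kappa_*\geq m$. This is enough if $n<96$, since then
$m+n\varrho\leq96m$. For $n\geq96$ take
\[ r=\lceil\varrho/6\rceil,\qquad s=\lfloor n/48\rfloor,\qquad
p=\lceil n/(4r)\rceil . \]
Then $r\leq\min\{m-1,\,n/5,\,\sqrt\tau\}$ and $s\geq2$. It follows that
\[ s+r(p+1)\leq n,\qquad rs/p\leq4r^2s/n\leq\tau/12 . \]
If $\tau\leq6m$, Lemma~\ref{exist}(a) applies to a badly approximable vector. If
$\tau>6m$, Lemma~\ref{exist}(b) applies. In both cases Proposition~\ref{multi}
gives $\kappa_*\geq rs\geq n\varrho/576$. Therefore
$m+n\varrho\leq577\kappa_*$.

\emph{The two special cases.} The bounds on $\kappa_*(n,3,2)$ are
Theorem~\ref{thm3} and Theorem~\ref{thm2} with $p=2$. In the last statement, the
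upper bound is Theorem~\ref{thm1}. The lower bound follows from
Lemma~\ref{exist}(b) and Proposition~\ref{multi}, with $r=m-1$, $p=1$ and
$s=n-2m+2$. \qed

\section{Concluding remarks}\label{s8}

We have not found the exact value of $\kappa_*(n,m,\tau)$. In particular, for
given $m\geq3$ and $\tau$, Conjecture~\ref{conj} remains undecided for finitely
many $n$. For $m=2$, the exponent $1/(2(n+2))$ is the analogue of the classical
$1/(2n)$, and we only claim that it is optimal asymptotically in $n$. The methods
of \cite{BM11,ZZ17,YL26} may well reduce $n+2$ by a bounded amount, and narrow
the gap for $\kappa_*(n,3,2)$.

Our examples contradict estimates whose constants are uniform in $f$, which is
the form of all the stability theorems quoted here. They do not address a family
$h+\varepsilon f$ with one fixed $f$ and constants depending on $f$.

Finally, the proof of Theorem~\ref{thm3} shows what a count of resonances at a
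typical frequency overlooks. An orbit can remain in a multiple resonance whose
modes have nearly dependent horizontal parts. The corresponding zone is much
longer than $\sqrt\varepsilon$, and it connects other resonances long before they
overlap. With two frequencies, Proposition~\ref{est1} shows that this brings no
gain over Chirikov's count. With three or more, it does.

\end{document}
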